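\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{restated}{Theorem \ref{thm:main}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Mom}{\operatorname{Mom}}
\newcommand{\cF}{\mathcal{F}}

\title{Bichromatic Closest Pair in Every Norm:\\ Doubly Logarithmic Approximation in Truly Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n$ points of $\R^d$ be coloured red and blue, and measure distances in an arbitrary norm. Approximate Bichromatic Closest Pair asks for a red and a blue point within distance $\alpha\rho$ whenever some such pair is within distance $\rho$. A doubly logarithmic factor $\alpha$ is known to be achievable in truly subquadratic time for $\ell_\infty$ (Indyk, FOCS '98), and a power of one for symmetric norms (Andoni et al., STOC '17). For general norms, the best published factor is $O(\log d)$ in the cell-probe model, and the published time-efficient factors are superpolylogarithmic.

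We show that every norm admits $\alpha=O(\log\log d)$ in expected time $n^{2-\varepsilon}d^{O(1)}$, where $\varepsilon>0$ is an absolute constant. The algorithm accesses the norm through an oracle, and it answers the question for all red points at once. It is built on iterated squaring and sampling, which Pagh, Stausholm and Thorup used to prove hardness for Jaccard similarity. Between each squaring and the following sampling we insert an averaging step, which keeps the sample size fixed at the cost of moving each point by a constant distance.
\end{abstract}

\section{Introduction}

Two laboratories merge their archives and want to know which records of the first already occur, up to noise, in the second. What counts as noise depends on the data. For histograms it may be a small transportation cost. For matrices it may be a perturbation of small operator norm. In other cases the user supplies a symmetric convex set of tolerated errors. These distances have little in common, except that each is given by a norm. Comparing all pairs of records always works, but it takes quadratic time. We ask what can be done faster for all norms at once.

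\medskip
We study the following batched form of Bichromatic Closest Pair. The input consists of a collection $\mathcal A\subset\R^d$ of \emph{red} points, a collection $\mathcal B\subset\R^d$ of \emph{blue} points, and a radius $\rho>0$. There are $n$ points in total. An \emph{$\alpha$-approximation} reports, for every red point that has a blue point within distance $\rho$, a blue point within distance $\alpha\rho$. In particular, it distinguishes instances with a red-blue pair at distance at most $\rho$ from instances in which all such pairs are at distance more than $\alpha\rho$.

\medskip
For $\ell_\infty$, Indyk's data structure \cite{indyk} gives $\alpha=O(\log\log d)$ in truly subquadratic time. Andoni et al.\ \cite{symmetric} obtained $\alpha=(\log\log n)^{O(1)}$ for all symmetric norms, and showed that their embedding method cannot be extended to general norms. This left open whether general norms allow a doubly logarithmic factor. The subsequent work on general norms reached $O(\log d)$ when only memory probes are counted \cite{gaps}, and a factor of the form $\exp((\log d)^{\Theta(1)})$ when computation is counted too \cite{holder}. We answer the question affirmatively for the batched problem.

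\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon>0$ such that the following holds for all $d\ge4$. For every norm on $\R^d$, given in standard position by an oracle with running time $T\ge d$, a Las Vegas algorithm computes an $O(\log\log d)$-approximation to Bichromatic Closest Pair in expected time $O(n^{2-\varepsilon}d^3T)$.
\end{theorem}

The oracle returns the norm of a vector and a subgradient. Every norm can be put in standard position by a change of basis; see Section~\ref{sec:problem}. The approximation factor is exponentially smaller than the $O(\log d)$ of \cite{gaps}, so even a time-efficient version of that result would not give Theorem~\ref{thm:main}.

\subsection{Techniques and Related Work}

Our starting point is the squaring-and-sampling reduction of Pagh, Stausholm and Thorup \cite{pst}. It replaces each vector by its tensor square, which squares all inner products, and then keeps a random sample of the coordinates. After $i$ rounds, inner products have been raised to the power $2^i$. They use this to widen gaps in a hardness proof, whereas we use it in an algorithm. Combining tensor powers with fast matrix multiplication to find correlated vectors is due to Valiant \cite{valiant}; see also \cite{acw,kkk}.

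The iteration cannot be applied as it stands. Its sample size grows as the normalised inner products shrink. Ours start at $d^{-O(1)}$, and we need the power $\Theta(\log n)$, so the sample would have size $d^{\Theta(\log n)}$. Some use of the geometry is needed, because a constant gap between inner products alone does not give truly subquadratic time under the Orthogonal Vectors Conjecture \cite{chen}.

The new step comes between squaring and sampling. For each point $x$, we look for a signed average of all the squared vectors that behaves like an average over the unit ball around $x$. If one exists with small weights, then a sample of fixed size represents it. If none exists, we obtain a low-rank test that accepts all neighbours of $x$ and rejects almost all other points, and $x$ can be dealt with by matrix multiplication. Each averaging moves a point by $O(1)$, and $O(\log\log d)$ rounds suffice.

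\medskip
Several ingredients are standard. Signed averages with positive semidefinite moment matrices are the pseudo-distributions of the sum-of-squares method \cite{lasserre}. We find them by a perceptron argument \cite{novikoff}. Lemma~\ref{lem:few} uses greedy low-rank approximation in the style of Frieze and Kannan \cite{fk}. The choice between separating the data and removing a dense ball goes back to \cite{indyk}, and the shifted grids are from Chan \cite{chan}.

\paragraph*{Other related work}
Under the Orthogonal Vectors Conjecture, no factor below $3$ is possible in truly subquadratic time, already for $\ell_\infty$ \cite{indyk,kosong}. Andoni, Paez, Singal and Zhang \cite{spanners} recently used batched nearest neighbour search as a black box for constructing spanners. For general norms they refer to the 2018 bounds above.

\section{Preliminaries}

\subsection{Notation}
Logarithms are to base 2, and $\tilde O$ hides powers of $\log n$. We write $\|\cdot\|$ for the given norm, $\|\cdot\|_2$ for the Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm. A \emph{functional} is a vector $w$ with $\ip wx\le\|x\|$ for all $x$. For a set $\cF$ of functionals we put $\|x\|_\cF=\max_{w\in\cF}|\ip wx|$, which is $0$ if $\cF$ is empty. We work on a real RAM with square roots. Rounding to integers is used only to place the input points in grid cells.

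\subsection{Bichromatic Closest Pair}\label{sec:problem}
The norm is in \emph{standard position} if $\|x\|_\infty\le\|x\|\le d\|x\|_\infty$ for all $x$. By Auerbach's lemma, every norm has a basis in which this holds. Every functional then satisfies $\|w\|_2\le\|w\|_1\le d$. On input $x$, the oracle returns $\|x\|$ and a functional $w_x$ with $\ip{w_x}x=\|x\|$.

We scale so that $\rho=1$, and call a pair $(x,y)$ \emph{near} if $\|x-y\|\le1$, regardless of colours. To handle a point by \emph{brute force} is to list its near pairs by comparing it with every other point, in time $O(nT)$.

\subsection{Bounded instances}\label{sec:bounded}
An instance is \emph{bounded} if it lies in an axis-parallel cube of side $d+1$. Its diameter, in both $\|\cdot\|$ and $\|\cdot\|_2$, is then at most
\[
\Delta=d^2+d .
\]
Until the last part of Section~\ref{sec:proof} we consider a bounded instance with $n$ points. We put $g=\lceil n^\gamma\rceil$ for a small absolute constant $\gamma>0$, and assume that $\Delta\le g$ and that $n$ exceeds a sufficiently large absolute constant. The exponents in all bounds of the form $g^{O(1)}$ below are independent of $\gamma$. We choose $\gamma$ last, so that all these bounds are at most $n^{1/20}$.

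\subsection{Filters}
A \emph{filter of rank $r$} for $U\times V$ is a matrix $F(x,y)=\ip{p_x}{q_y}$, given by vectors $p_x,q_y\in\R^r$, such that $F(x,y)\ge1$ for every near pair. Its \emph{mass} is $\|F\|_F^2$.

\begin{lemma}\label{lem:list}
Let $|U|,|V|\le n$ and $n^{-1/2}\le\kappa\le1$. Given a filter for $U\times V$ of rank $r\le n^{1/20}$ and mass at most $\kappa n^2$, we can list all near pairs in $U\times V$ in time $\tilde O(\sqrt\kappa\,n^2T)$.
\end{lemma}
\begin{proof}
Let $s=\lceil\kappa^{-1/4}\rceil$. Split each of $U$ and $V$ into $K=\lceil n/s\rceil$ groups of at most $s$ points. For groups $U'$ and $V'$,
\[
\sum_{x\in U',\,y\in V'}F(x,y)^2=\Big\langle\sum_{x\in U'}p_x\otimes p_x,\ \sum_{y\in V'}q_y\otimes q_y\Big\rangle .
\]
The vectors on the right are formed in time $O(nr^2)$. All the sums are then the entries of a $K\times r^2\times K$ matrix product. Since $r^2\le K^{0.17}$, Coppersmith's algorithm \cite{coppersmith} computes it with $\tilde O(K^2)=\tilde O(\sqrt\kappa\,n^2)$ operations. A pair of groups containing a near pair has sum at least 1, and at most $\kappa n^2$ pairs of groups have such a sum. We search each of them in time $O(s^2T)$.
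\end{proof}

\section{Overview of the operations used}

Suppose that the data has mean zero, that $\|x\|$ is large, and that $|\ip{w_x}y|\le9$ for nearly all data points $y$. A high power of $\ip{w_x}y/18$ is then huge when $y$ is near $x$, and small for typical $y$. The first three operations below imitate such a power in low dimension. The fourth deals with data for which the supposition fails.

\begin{itemize}
\item \textbf{Squaring:} The vector $m$ that currently represents a point is replaced by $m\otimes m$. This doubles the power.
\item \textbf{Averaging:} Each point either obtains a filter and leaves the computation, or replaces its squared vector by a signed average, with small weights, of all the squared vectors.
\item \textbf{Sampling:} The weights are restricted to a common random sample of the points. The restricted weights become the new representing vector, so its dimension is the sample size.
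\item \textbf{Localising:} When a functional turns out not to be concentrated, we record it. From then on we work inside balls of the seminorm defined by the recorded functionals.
\end{itemize}

Section~\ref{sec:details} analyses the first three operations, and Section~\ref{sec:main} adds the fourth.

\section{The squaring-and-sampling step: details}\label{sec:details}

Throughout this section $Q$ is a nonempty subset of the instance, translated to have mean zero. Thus $\|x\|,\|x\|_2\le\Delta$ for $x\in Q$. Let $j_0\ge0$ be the largest integer with $\Delta^{2^{j_0}}\le g$, and put
\[
L=3+\lceil\log\log\Delta\rceil,\qquad t=j_0+L,\qquad \eta=g^{-3},\qquad N=16g^{18},\qquad c=72+2L .
\]
Since $\frac12\log g<2^{j_0}\log\Delta\le\log g$, we have
\begin{equation}\label{eq:t}
4\log g<2^t\le16\log g .
\end{equation}
In particular $2L\le g$. We will square $t$ times, and average and sample after each of the last $L$ squarings.

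\subsection{Averaging}

\begin{lemma}\label{lem:average}
Let $S$ be a finite set and $\phi:S\to\R^r$. Write $\E$ for the average over $S$, and suppose that $\E\phi$ and $\E\phi\phi^\top$ are given. Let $\mathcal H$ be a family of affine functions on $\R^r$ with $|H(\phi(y))|\le\Lambda$ for all $H\in\mathcal H$ and $y\in S$, where $\Lambda\ge1$. Suppose that, given $\psi\in\R^r$, we can find $H\in\mathcal H$ with $H(\psi)<-\eta$ or decide that there is none. With $O(g^2\Lambda^2/\eta^2)$ such calls, and $O(r^2)$ further operations per call, we can find one of the following affine functions of $\phi$.
\begin{enumerate}
\item[(a)] A function $u$ with $\E u=1$, $\E u^2\le g^2$ and $H(\E[u\phi])\ge-\eta$ for all $H\in\mathcal H$.
\item[(b)] A function $F$ with $\E F^2\le8/g^2$, such that $F(y)\ge1$ for every $y\in S$ that satisfies $H(\phi(y))\ge0$ for all $H\in\mathcal H$.
\end{enumerate}
\end{lemma}
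\begin{proof}
Regard each $H$ as the function $y\mapsto H(\phi(y))$ on $S$, and let $\beta=\eta/\Lambda^2$. Start with the function $v=0$ and the number $\lambda=0$. While $\lambda<g^2/4$ and some $H$ has $H(\E[(1+v)\phi])<-\eta$, update
\[
v\leftarrow v+\beta(H-\E H),\qquad \lambda\leftarrow\lambda-\beta\,\E H .
\]
We store $v$ by its coefficients, so all averages can be computed from the given moments.

We always have $\E v=0$. Hence the chosen $H$ satisfies $\E H+\E[vH]<-\eta$, and the update increases $\E v^2$ by at most
\[
2\beta\,\E[vH]+\beta^2\Lambda^2\le-2\beta\,\E H-\beta\eta .
\]
After $i$ updates, therefore, $0\le\E v^2\le2\lambda-i\beta\eta$. This bounds the number of updates by $1+g^2/(2\beta\eta)$.

If the loop ends with $\lambda<g^2/4$, then $u=1+v$ satisfies (a), as $\E u^2\le1+g^2/2$. Otherwise let $F=v/\lambda$, so that $\E F^2\le2/\lambda\le8/g^2$. The function $v-\lambda$ is a nonnegative combination of members of $\mathcal H$, which gives (b).
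\end{proof}

\subsection{Landmarks and states}\label{sec:states}

Draw $g^{40}$ points $z$ independently and uniformly from $Q$. We call their functionals $w_z$ the \emph{landmarks}. A point $x\in Q$ is an \emph{outlier} for $w$ if $|\ip wx|>9$. If some landmark has more than $|Q|/g^{41}$ outliers, we stop and return that landmark. Otherwise at most $|Q|/g$ points are outliers for some landmark. We handle them by brute force and let $Q_{j_0}$ be the set of remaining points.

At level $j$, each point $x$ of a set $Q_j$ has a \emph{state} $(m_0(x),\dots,m_j(x))$, a tuple of vectors of dimension at most $N$. Functionals are represented by maps $h_0,\dots,h_j$, where $h_0(w)=w/18$. Consecutive levels are linked by linear maps $R_i$ from vectors to symmetric matrices. For all $w$ and $m$, these will satisfy
\begin{equation}\label{eq:link}
\ip{h_{i+1}(w)}{m}=h_i(w)^\top R_i(m)\,h_i(w),\qquad \|R_i(m)\|_F\le4g^4\|m\|_2 .
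\end{equation}
For a vector $m$ and a symmetric matrix $M$, write
\[
\Mom(m,M)=\begin{pmatrix}1&m^\top\\ m&M\end{pmatrix}.
\]
Let $k=j-j_0$, where $0\le k\le L$. The state of $x$ is \emph{valid} if the following hold.
\begin{enumerate}
\item[(S1)] $\|m_0(x)-x\|\le2k$.
\item[(S2)] $\|m_i(x)\|_2\le g^2+k\le 2g^2$ for $i\le j$.
\item[(S3)] $\Mom\big(m_i(x),R_i(m_{i+1}(x))\big)\succeq-2k\eta I$ for $i<j$.
\item[(S4)] $\|h_j(w)\|_2\le g$ and $|\ip{h_j(w)}{m_j(x)}|\le0.7$ for every landmark $w$.
\end{enumerate}

The first $j_0$ squarings are exact. Let $m_0(x)=x$. For $i<j_0$, put
\[
m_{i+1}(x)=m_i(x)\otimes m_i(x),\qquad h_{i+1}(w)=h_i(w)\otimes h_i(w),
\]
and let $R_i(m)$ be the symmetric part of $m$ viewed as a square matrix. Then \eqref{eq:link} holds. For $i\le j_0$, the dimension of level $i$ and the norms $\|m_i(x)\|_2$ and $\|h_i(w)\|_2$ are at most $\Delta^{2^i}\le g$, for every functional $w$. The matrices in (S3) are positive semidefinite. Finally, $\ip{h_{j_0}(w)}{m_{j_0}(x)}=(\ip wx/18)^{2^{j_0}}$ has absolute value at most $1/2$ unless $x$ is an outlier for $w$. So all points of $Q_{j_0}$ have valid states.

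\subsection{Subsampling}

\begin{lemma}\label{lem:round}
Let $j_0\le j<t$, and suppose that all points of $Q_j\ne\emptyset$ have valid states at level $j$. In expected time $\tilde O(n^2T/g)$ we can compute a set $Q_{j+1}\subseteq Q_j$ with valid states at level $j+1$, and list all near pairs of $Q_j$ that have an endpoint outside $Q_{j+1}$.
\end{lemma}
\begin{proof}
\emph{Squaring.} For $y\in Q_j$ let
\[
\phi(y)=\big(m_0(y),\dots,m_j(y),\ m_j(y)m_j(y)^\top\big).
\]
This vector has dimension $g^{O(1)}$. We compute its first and second moments over $Q_j$ once.

\emph{Averaging.} For $x\in Q_j$, let $\mathcal H_x$ consist of the following affine functions of $(m_0,\dots,m_j,M)$. Here $p$ ranges over Euclidean unit vectors of the appropriate dimension.
\begin{align*}
&2k+1-\ip w{m_0-x} &&\text{for every functional $w$,}\\
&g^2+k-\ip p{m_i} &&\text{for $i\le j$,}\\
&p^\top\Mom(m_i,R_i(m_{i+1}))\,p+2k\eta &&\text{for $i<j$,}\\
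&p^\top\Mom(m_j,M)\,p,\\
&\tfrac12-h_j(w)^\top Mh_j(w) &&\text{for every landmark $w$.}
\end{align*}
If $y\in Q_j$ is near $x$, then all these functions are nonnegative at $\phi(y)$. For the first family this follows from (S1) and the triangle inequality. For the others it follows from (S2), (S3), the fact that $\Mom(m,mm^\top)\succeq0$, and (S4). By (S1), (S2), (S4) and \eqref{eq:link}, all the functions are bounded by $g^{O(1)}$ in absolute value on $\phi(Q_j)$.

A function with value below $-\eta$ can be found in time $g^{O(1)}T$. The first family needs one oracle call, and the second a Euclidean norm computation. For the third and fourth, symmetric Gaussian elimination either verifies that a matrix is positive semidefinite or produces a violating vector. The fifth family is checked directly.

Apply Lemma~\ref{lem:average} with $S=Q_j$ to each $\mathcal H_x$, in total time $ng^{O(1)}T$. The points with outcome (b) form the rows of a filter against $Q_j$, of rank $g^{O(1)}$ and mass at most $8n^2/g^2$. We list their near pairs by Lemma~\ref{lem:list}, in time $\tilde O(n^2T/g)$, and remove them. Every other point $x$ has weights $u_x$ as in (a). Write
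\[
\E[u_x\phi]=(\bar m_0,\dots,\bar m_j,\bar M).
\]

\emph{Sampling.} Now draw $z_1,\dots,z_N$ independently and uniformly from $Q_j$, including the points just removed. Let $q_{j,\ell}=m_j(z_\ell)$, taken from the level-$j$ states, and define
\begin{equation}\label{eq:sample}
h_{j+1}(w)=\frac1{\sqrt N}\Big(\ip{h_j(w)}{q_{j,\ell}}^2\Big)_{\ell\le N},\qquad
R_j(m)=\frac1{\sqrt N}\sum_{\ell\le N}m(\ell)\,q_{j,\ell}q_{j,\ell}^\top .
\end{equation}
The identity in \eqref{eq:link} is immediate, and the inequality follows from (S2) and Cauchy--Schwarz. The new state of $x$ is $(\bar m_0,\dots,\bar m_j,m_{j+1})$, where
\[
m_{j+1}=\frac1{\sqrt N}\big(u_x(z_\ell)\big)_{\ell\le N}.
\]

The function $u_x$ does not depend on this sample. Hence $\|m_{j+1}\|_2^2$ has expectation $\E u_x^2\le g^2$. Moreover, $R_j(m_{j+1})$ is the mean of $N$ independent matrices with expectation $\bar M$, so the expectation of $\|R_j(m_{j+1})-\bar M\|_F^2$ is at most $g^2(2g^2)^4/N=g^{-8}$. By Markov's inequality,
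\begin{equation}\label{eq:success}
\|m_{j+1}\|_2\le g^2\qquad\text{and}\qquad\|R_j(m_{j+1})-\bar M\|_F\le\eta
\end{equation}
hold with probability at least $1-2g^{-2}$. The points for which \eqref{eq:success} fails are handled by brute force and removed, in expected time $O(n^2T/g^2)$. The remaining points form $Q_{j+1}$.

\emph{Validity.} Every function in $\mathcal H_x$ is at least $-\eta$ at $(\bar m_0,\dots,\bar m_j,\bar M)$. The first two families and \eqref{eq:success} give (S1) and (S2) with $k+1$ in place of $k$. The third family gives (S3) for $i<j$. The fourth gives $\Mom(\bar m_j,\bar M)\succeq-\eta I$, and so $\Mom(\bar m_j,R_j(m_{j+1}))\succeq-2\eta I$ by \eqref{eq:success}. This is (S3) for $i=j$.

For (S4), let $w$ be a landmark and $h=h_j(w)$. By (S4) at level $j$ and \eqref{eq:sample}, we have $\|h_{j+1}(w)\|_2\le1$. The fourth and fifth families give $-\eta g^2\le h^\top\bar Mh\le\frac12+\eta$. By \eqref{eq:link} and \eqref{eq:success}, the value $\ip{h_{j+1}(w)}{m_{j+1}}$ differs from $h^\top\bar Mh$ by at most $\eta g^2=1/g$. Its absolute value is thus at most $\frac12+\frac2g\le0.7$.
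\end{proof}

\subsection{Combining the bounds}

We apply Lemma~\ref{lem:round} for $j=j_0,\dots,t-1$. If some $Q_j$ is empty, we stop and put $Q_t=\emptyset$. Otherwise, call a functional $w$ \emph{tame} if
\[
|\ip{h_j(w)}{q_{j,\ell}}|\le1\qquad\text{for all $j_0\le j<t$ and $\ell\le N$.}
\]
Every landmark is tame by (S4). By \eqref{eq:sample} and the bounds for the exact levels, a tame functional has $\|h_i(w)\|_2\le g$ for all $i\le t$.

\begin{lemma}\label{lem:diagonal}
If $x\in Q_t$ and $\|x\|>c$, then $w_x$ is not tame.
\end{lemma}
\begin{proof}
Suppose that $w=w_x$ is tame. Let $a_i=\ip{h_i(w)}{m_i(x)}$, using the level-$t$ state of $x$. By (S1),
\[
a_0\ge(\|x\|-2L)/18\ge4 .
\]
Let $\xi=2L\eta\le g^{-2}$. Evaluate the quadratic form in (S3) at the vector $(-a_i,h_i(w))$. By \eqref{eq:link} this gives
\[
a_i^2-2a_i^2+a_{i+1}\ge-\xi\,(a_i^2+g^2).
\]
Hence $a_{i+1}\ge\frac34a_i^2-1$, which is at least $a_i^2/2$ whenever $a_i\ge2$. By induction $a_i\ge2\cdot2^{2^i}$, so $a_t>2g^4$ by \eqref{eq:t}. But $a_t\le\|h_t(w)\|_2\,\|m_t(x)\|_2\le2g^3$, a contradiction.
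\end{proof}

The maps $h_j$ depend on the landmarks, so showing that most functionals are tame requires a uniform bound. We use two known results.
\begin{itemize}
\item Suppose that membership in a family of sets is described by a fixed Boolean formula in $s$ polynomial inequalities, each of degree at most $D$ in the point and in $b$ real parameters. Then the family has VC dimension at most $2b\log(8eDs)$ \cite{gj}.
\item For a family of VC dimension $v\ge1$, a sample of $O(g(v\log g+\log n))$ independent points meets every set of probability more than $1/g$, except with probability $n^{-2}$ \cite{behw}.
\end{itemize}

\begin{lemma}\label{lem:survivors}
Except with probability $n^{-2}$ over the choice of the landmarks, at most $|Q|/g$ points $x\in Q_t$ have $\|x\|>c$, whatever the later random choices are.
\end{lemma}
\begin{proof}
Treat the entries of the vectors $q_{j,\ell}$ as free real parameters. There are at most $LN^2$ of them. By \eqref{eq:sample}, each $\ip{h_j(w)}{q_{j,\ell}}$ is a fixed polynomial of degree at most $2^{t+1}$ in $w$ and these parameters. Failure to be tame is a disjunction of $2LN$ inequalities in these polynomials. As the parameters vary, the sets
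\[
\{x\in Q:\ w_x\text{ is not tame}\}
\]
therefore form a family of VC dimension $O(LN^2\log g)=O(g^{37})$. This family is fixed before the landmarks are drawn. Except with probability $n^{-2}$, the $g^{40}$ sampled points meet each of its members of size more than $|Q|/g$. They avoid the member that actually arises, since all landmarks are tame. That member thus has size at most $|Q|/g$, and Lemma~\ref{lem:diagonal} applies.
\end{proof}

\subsection{Summing up}

\begin{lemma}\label{lem:core}
There is a randomised procedure that, given $Q$, has one of the following two outcomes.
\begin{enumerate}
\item[(i)] In time $ng^{O(1)}T$, it returns a functional $w$ such that $|\ip w{x-y}|>8$ for at least $|Q|^2/g^{42}$ ordered pairs $(x,y)\in Q^2$.
\item[(ii)] It returns a set $C\subseteq Q$ of diameter at most $2c$ and lists all near pairs of $Q$ that are not contained in $C$.
\end{enumerate}
Outside an event of probability at most $n^{-2}$, the expected time for outcome (ii) is $\tilde O(n^2T/g)$. On that event it is $\tilde O(n^2T)$.
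\end{lemma}
\begin{proof}
Suppose that the test in Section~\ref{sec:states} returns a landmark $w$. Since $Q$ has mean zero, an outlier $x$ for $w$ satisfies
\[
9<\E_{y\in Q}|\ip w{x-y}|\le8+\Delta\Pr_{y\in Q}\big[|\ip w{x-y}|>8\big].
\]
There are more than $|Q|/g^{41}$ outliers and $\Delta\le g$, so (i) holds.

Otherwise compute $Q_t$, let $C=\{x\in Q:\|x\|\le c\}$, and handle $Q_t\setminus C$ by brute force. A near pair with an endpoint outside $Q_t$ is listed when the first of its endpoints is removed. A near pair inside $Q_t$ is either contained in $C$ or listed in the last step. The time bounds follow from Lemmas~\ref{lem:round} and~\ref{lem:survivors}.
\end{proof}

\section{Main Result}\label{sec:main}

It remains to make use of outcome (i). Our goal is the theorem from the introduction.

\begin{restated}
There is an absolute constant $\varepsilon>0$ such that the following holds for all $d\ge4$. For every norm on $\R^d$, given in standard position by an oracle with running time $T\ge d$, a Las Vegas algorithm computes an $O(\log\log d)$-approximation to Bichromatic Closest Pair in expected time $O(n^{2-\varepsilon}d^3T)$.
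\end{restated}

\subsection{Intuition}
We collect functionals in a set $\cF$ and apply Lemma~\ref{lem:core} to heavy balls of the seminorm $\|\cdot\|_\cF$. Outcome (ii) lets us delete many points. Outcome (i) gives a functional that separates many pairs not separated before. Neither can happen too often. When no heavy ball is left, a small number of functionals separates almost all pairs, and the next lemma turns these functionals into a filter.

\subsection{Supporting Lemma}

\begin{lemma}\label{lem:few}
Let $P$ be a subset of the instance, and let $\cF$ be a set of $g^{O(1)}$ functionals that is closed under negation. Let $1/g\le\delta\le1$, and suppose that at most $\delta n^2$ ordered pairs $(x,y)\in P^2$ have $\|x-y\|_\cF\le3$. In time $ng^{O(1)}$ we can compute a filter for $P\times P$ of rank $g^{O(1)}$ and mass at most $2\sqrt\delta\,n^2$.
\end{lemma}
\begin{proof}
Translate so that a point of $P$ is the origin, and let $J$ be the all-ones $P\times P$ matrix. We maintain a matrix $F$, in factored form, that equals 1 on all near pairs and satisfies
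\begin{equation}\label{eq:inv}
\sum_{x,y}F(x,y)=\|F\|_F^2=:f .
\end{equation}
Initially $F=J$. Suppose that $f>2\sqrt\delta\,n^2$. We show how to decrease $f$.

Let $G=FF^\top$. The entries of $G$ sum to $\|F^\top\mathbf 1\|_2^2\ge f^2/n$, and $\|G\|_F\le f$. By Cauchy--Schwarz, the pairs with $\|x-y\|_\cF\le3$ contribute at most $f\sqrt\delta\,n\le f^2/(2n)$ to this sum. Applying Cauchy--Schwarz to the other pairs gives
\[
\sum_{\|x-y\|_\cF>3}G(x,y)^2\ge\frac{f^4}{4n^4}.
\]
For each of those pairs there are $w\in\cF$ and an integer $s\in[-\Delta,\Delta]$ with $\ip wx\le s$ and $\ip wy>s+2$. Let $B=|\cF|(2\Delta+1)$ be the number of choices of $(w,s)$. Write $\Pi_s$ for the diagonal projection onto $\{x:\ip wx\le s\}$. For some choice of $(w,s)$ we then have
\[
\|\Pi_sG(I-\Pi_{s+2})\|_F^2\ge\frac{f^4}{4n^4B}.
\]
Put $E_1=\Pi_sF(I-\Pi_{s+1})$ and $E_2=(I-\Pi_{s+2})F\,\Pi_{s+1}$. Each is the restriction of $F$ to a rectangle that contains no near pair, and
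\[
\Pi_sG(I-\Pi_{s+2})=E_1F^\top(I-\Pi_{s+2})+\Pi_s(E_2F^\top)^\top .
\]
So some $E\in\{E_1,E_2\}$ has $\|EF^\top\|_F^2\ge f^4/(16n^4B)$. The squared lengths of the rows of $F$ sum to $f$. Hence some nonzero row $v$ of $F$ satisfies
\[
\frac{\|Ev\|_2^2}{\|v\|_2^2}\ge\frac{f^3}{16n^4B}\ge\frac{\delta^{3/2}n^2}{2B}.
\]
Set the entries of $v$ outside the columns of the rectangle to zero. This does not decrease the ratio. Now subtract $Evv^\top/\|v\|_2^2$ from $F$. The subtracted matrix is supported on the rectangle, so $F$ is unchanged on near pairs, and $\|F\|_F^2$ decreases by exactly $\|Ev\|_2^2/\|v\|_2^2$.

Finally, replace $F$ by the matrix of least Frobenius norm on the line through $F$ and $J$. It still equals 1 on near pairs. It is orthogonal to its difference from $J$, which restores \eqref{eq:inv}.

Since initially $f\le n^2$, there are at most $2B\delta^{-3/2}=g^{O(1)}$ steps. Throughout, $F$ equals $J$ plus one rank-one term per step. To find $E$ and $v$, we try all $2B$ rectangles. If $F$ has $r$ terms, the values $\|Ev\|_2^2$ and $\|v\|_2^2$ for all rows $v$ are obtained from $r\times r$ Gram matrices in time $O(nr^2+r^3)$ per rectangle.
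\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}
Consider first a bounded instance that satisfies the assumptions of Section~\ref{sec:bounded}. Let $P$ initially contain all the points, and let $\cF=\emptyset$. Call $x\in P$ \emph{heavy} if at least $n/\sqrt g$ points $y\in P$ have $\|x-y\|_\cF\le3$. While $P$ is nonempty, repeat the following.
\begin{enumerate}
\item Sample $\lceil3\sqrt g\ln n\rceil$ points of $P$. If none is heavy, leave the loop. Otherwise let $x$ be a heavy point, and apply Lemma~\ref{lem:core} to $Q=\{y\in P:\|x-y\|_\cF\le4\}$.
\item On outcome (i), add $w$ and $-w$ to $\cF$.
\item On outcome (ii), report the listed near pairs that are bichromatic. If $C$ contains a blue point, report it for every red point of $C$. Then delete from $P$ all $y$ with $\|x-y\|_\cF\le3$.
\end{enumerate}
After the loop, run the algorithm of Lemma~\ref{lem:few} on $P$ with $\delta=2/\sqrt g$. List the near pairs of $P$ by Lemma~\ref{lem:list}, and report the bichromatic ones. If the algorithm of Lemma~\ref{lem:few} ever fails to make its guaranteed progress, handle $P$ by brute force instead.

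\emph{Correctness.} Every reported pair has distance at most $2c$. Let $(a,b)$ be a near pair with $a$ red and $b$ blue. If neither point is ever deleted, the pair is listed at the end. Otherwise consider the first iteration that deletes one of them. Since $\|a-b\|_\cF\le1$, both lie in $Q$ in that iteration. Either the pair is listed, or both points lie in $C$. In each case a blue point is reported for $a$. The approximation factor is
\[
2c=156+4\lceil\log\log(d^2+d)\rceil .
\]

\emph{Number of iterations.} Outcome (ii) deletes at least $n/\sqrt g$ points, so it occurs at most $\sqrt g$ times. For outcome (i), count the ordered pairs of $P$ at $\|\cdot\|_\cF$-distance at most 8. This count never increases, and it includes all pairs of $Q$. Outcome (i) lowers it by at least $|Q|^2/g^{42}\ge n^2/g^{43}$. So outcome (i) occurs at most $g^{43}$ times, and $|\cF|=g^{O(1)}$.

\emph{Running time.} The tests for heavy points and all calls with outcome (i) take total time $ng^{O(1)}T$. The calls with outcome (ii) take expected total time $\tilde O(n^2T/\sqrt g)$. The exceptional events of Lemma~\ref{lem:core} add only $\tilde O(T)$ per call in expectation.

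If at least $n/\sqrt g$ points are heavy, step 1 misses all of them with probability at most $n^{-3}$. So, except with probability $n^{-2}$, fewer than $n/\sqrt g$ points are heavy when the loop ends. At most $2n^2/\sqrt g$ ordered pairs then have $\|x-y\|_\cF\le3$, and Lemma~\ref{lem:few} applies. It gives a filter of mass at most $3g^{-1/4}n^2$, so the final listing takes time $\tilde O(n^2T/g^{1/8})$. The expected total is $O(n^{2-\varepsilon}T)$ for $\varepsilon=\gamma/9$.

\emph{General instances.} If a bounded instance has $\Delta>g$, or if $n$ is below the required constant, we use brute force. Then $n^\gamma=O(\Delta)$, so this takes time $O(n^{2-\varepsilon}\Delta T)$. Hence every bounded instance is solved in expected time $O(n^{2-\varepsilon}d^2T)$.

For an arbitrary instance, consider the $d+1$ grids of half-open cubes of side $d+1$ that are shifted by $(i,\dots,i)$, for $i=0,\dots,d$. The points of a near pair differ by at most 1 in each coordinate, so each coordinate separates them in at most one grid. They therefore share a cell in some grid. We solve the bounded instance in every nonempty cell of every grid. The cell sizes $n_1,n_2,\dots$ of one grid satisfy $\sum_i n_i^{2-\varepsilon}\le n^{2-\varepsilon}$, so the expected total time is $O(n^{2-\varepsilon}d^3T)$.
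\end{proof}

\section{Final Comments}

The proof uses $d$ only as a common upper bound on the dimension and on the ratio $\|x\|/\|x\|_\infty$. A basis in which $\|x\|_\infty\le\|x\|\le d^{O(1)}\|x\|_\infty$ therefore suffices, at the cost of a larger power of $d$ in the running time. If the distances from the red points to their nearest blue points lie in a known range of ratio $\Phi\ge2$, then trying $O(\log\Phi)$ radii gives an $O(\log\log d)$-approximate nearest neighbour for every red point.

\medskip
Theorem~\ref{thm:main} concerns batches of queries and does not give an online data structure. The constant $\varepsilon$ is very small, and we have not tried to optimise it. The main remaining question is whether a constant factor is possible for every norm in truly subquadratic time. In our proof, the only loss that grows with $d$ is the drift in (S1), which increases by a constant in each of the $L$ rounds.

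\end{document}
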